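\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CV}{\mathcal V}
\newcommand{\BG}{\boldsymbol\Gamma}
\newcommand{\BPsi}{\boldsymbol\Psi}
\newcommand{\BS}{\mathbf S}
\newcommand{\bx}{\mathbf x}
\newcommand{\sn}{\mathsf n}
\newcommand{\sm}{\mathsf m}
\newcommand{\sk}{\mathsf k}
\newcommand{\SN}{\mathsf N}
\newcommand{\SG}{\mathsf G}
\newcommand{\SB}{\mathsf B}
\newcommand{\SM}{\mathsf M}
\newcommand{\Ss}{\mathsf S}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\1}{\mathbf 1}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
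\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Density matrix of a heavy atom]{Eigenvalue asymptotics for the one-particle density matrix of a heavy atom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of the one-particle density matrix of a ground state of the neutral atom with $Z$ electrons. We prove that, as $Z\to\infty$, one has $\lambda_k\sim Z^{-4/3}\Theta(k/Z)$ uniformly in all $k\ge(1+\eta)Z$, and $1-\lambda_k\sim Z^{-4/3}\Theta(k/Z)$ uniformly in $\eta Z\le k\le(1-\eta)Z$. The function $\Theta$ is explicit. In particular, the law $\lambda_k\sim(A/k)^{8/3}$ holds as soon as the number of orbitals per electron is large, and $A$ is given by the Thomas--Fermi density.
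\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a positive integer, and let
\begin{equation}\label{eq:ham}
\CH_n=\sum_{j=1}^n\Big(-\Delta_j-\frac Z{|x_j|}\Big)+\sum_{1\le j<l\le n}\frac1{|x_j-x_l|}
\end{equation}
be the Schr\"odinger operator of $n$ electrons in the field of a nucleus of charge $Z$. It acts in the space $\CF_n$ of antisymmetric square integrable functions of $n$ positions and $n$ spins, each spin taking two values. We write $E_n$ for the bottom of its spectrum. By Zhislin's theorem $E_Z$ is an eigenvalue, and $\psi$ denotes an arbitrary normalized eigenfunction: $\CH_Z\psi=E_Z\psi$. Its one-particle density matrix is the kernel
\[
\gamma(x,y)=Z\int\overline{\psi(x,\hat\bx)}\,\psi(y,\hat\bx)\,d\hat\bx,\qquad \hat\bx=(x_2,\dots,x_Z).
\]
Here and below spin indices are suppressed, and integrals include spin sums where appropriate. The operator $\BG$ with this kernel satisfies $0\le\BG\le I$ and $\tr\BG=Z$. Its eigenvalues $\lambda_1\ge\lambda_2\ge\dots$ are the natural occupation numbers. They measure how well $\psi$ can be represented with finitely many orbitals.

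Two kinds of results on these numbers are known. The first concerns a fixed atom. Friesecke \cite{Fr} showed that $\BG$ has infinite rank. Sobolev \cite{So1,So2} proved that $k^{8/3}\lambda_k\to A^{8/3}$ as $k\to\infty$, a law suggested for two electrons by the calculations in \cite{CP}. Refinements, the spinless case, and an analogue for the M\"uller functional are in \cite{So3}, \cite{FS} and \cite{FMNS}. In the law of \cite{So2} the coefficient $A$ is expressed through the unknown function $\psi$, and it is not known how large $k$ must be before the formula becomes accurate. In computations $k$ is a moderate multiple of the number of electrons, so this is a real limitation. The second kind of result concerns $Z\to\infty$. The work of Bach \cite{Ba} and of Graf and Solovej \cite{GS} rests on bounds of the form $\tr(\BG-\BG^2)\lesssim Z^{1-c}$. They show that most eigenvalues are near $0$ or $1$, but they do not give the size of any one of them.

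We determine the eigenvalues themselves. The following is a short form of the result.

\begin{thm}\label{thm:main}
There is an explicit positive continuous function $\Theta$ on $(0,1)\cup(1,\infty)$ such that for every $\eta\in(0,1/2)$, as $Z\to\infty$,
\begin{equation}\label{eq:main}
\sup_{k\ge(1+\eta)Z}\Big|\frac{Z^{4/3}\lambda_k}{\Theta(k/Z)}-1\Big|\to0,\qquad
\sup_{\eta Z\le k\le(1-\eta)Z}\Big|\frac{Z^{4/3}(1-\lambda_k)}{\Theta(k/Z)}-1\Big|\to0 .
\end{equation}
Moreover, $\Theta(s)\sim(\alpha/s)^{8/3}$ as $s\to\infty$, with an explicit $\alpha>0$.
\end{thm}

The formulas for $\Theta$ and $\alpha$ are given in Theorem \ref{thm:compl}. No hypothesis on $\psi$ is made, and the ground state may be degenerate. The first supremum runs over an infinite range of $k$. The theorem leaves out only the windows $k=o(Z)$ and $|k-Z|=o(Z)$, and it gives no rate of convergence.

The function $\Theta$ is built from the second-order momentum distribution of the electron gas. This distribution goes back to Daniel and Vosko \cite{DV}, and its high-momentum tail to Kimball \cite{Ki}. For the Fermi gas on a torus in the mean-field regime the correlation energy is known \cite{CHN}, and formulas of Daniel--Vosko type have been derived for trial states \cite{BL,BLN}. We obtain the second-order formula for the true ground state of the atom, see Theorem \ref{thm:local}.

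Here is the plan of the proof. As in \cite{So2}, we factorize $\BG=\BPsi_+^*\BPsi_+$, where $\BPsi_+$ removes one electron from $\psi$. In the same way $I-\BG$ is factorized by adding an electron. We then work with the eigenvalue equation, and we use energy asymptotics only to Thomas--Fermi accuracy. The kernels of the two factors satisfy Schr\"odinger equations with operator coefficients, which are elliptic away from the local Fermi sphere. Such equations are known in field theory as pull-through formulas, see e.g. \cite{BFS}. The long waves in the potential are not small, but they are nearly constant on the scale of the wavelength, and we remove them by iteration. The short waves carry the small factor $Z^{-2/3}$. This shows that the kernels are of size $Z^{-2/3}$, and hence that $\psi$ looks locally like a free Fermi gas. A second use of the equation identifies the leading term. It is a cubic polynomial in creation and annihilation operators applied to $\psi$, and its singular values can be counted.

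It remains to show that the outer electrons, which Thomas--Fermi theory does not control, contribute few eigenvalues. For this we prove a screening inequality, uniform in $Z$, in the form of an operator bound.

Section \ref{sect:main} contains the complete statements and the factorization. Section \ref{sect:compact} collects facts on compact operators. The screening inequality and the a priori bounds are proved in Section \ref{sect:screen}, and the pull-through estimate in Section \ref{sect:pull}. The cubic approximation is constructed in Section \ref{sect:model}, and Section \ref{sect:proofs} finishes the proofs.

We close with some notation.

\textit{Bounds.} We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $Z$, of $\psi$, and of the points and scales involved. Constants may depend on exponents such as $p$ and $M$, and on the cut-offs that have been fixed.

\textit{Fourier multipliers.} We use $D=-i\nabla$, $\hat f(\xi)=\int e^{-i\xi x}f(x)dx$ and $\jap x=(1+|x|^2)^{1/2}$. We fix a radial $\beta\in C_0^\infty(\R^3)$ with $0\le\beta\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. We put $\omega_P(x)=P^3\jap{Px}^{-4}$.

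\textit{Expectations.} The symbol $\E$ denotes the expectation with respect to $|\psi|^2$, and $\rho$ is the one-particle density of $\psi$. Let $\sm$ be a symmetric function of configurations with any number of particles. Let $\sm^*(\bx)$ be the supremum of $|\sm|$ over the configurations obtained from $\bx$ by at most three additions or removals of a particle. We write
\[
\sm=O_*(t)\qquad\text{if}\qquad \E(\sm^*)^p\le C_pt^p\ \text{ for all }p\ge1.
\]

\section{The limiting profile. Details of the main result}\label{sect:main}

\subsection{The profile}
Let $\varphi$ and $\varrho$ be the Thomas--Fermi potential and density of the neutral atom of unit charge:
\[
\varphi=|x|^{-1}-\varrho*|x|^{-1},\qquad \varrho=\frac{\varphi^{3/2}}{3\pi^2},\qquad\int\varrho=1 .
\]
The function $\varphi$ is radial, smooth for $x\ne0$, strictly decreasing in $|x|$, and comparable to $\min\{|x|^{-1},|x|^{-4}\}$, see \cite{Li81}. We put $\varphi_Z(x)=Z^{4/3}\varphi(Z^{1/3}x)$ and $\varrho_Z(x)=Z^2\varrho(Z^{1/3}x)$.

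For $|\xi|\neq1$ let $\mathcal R(\xi)$ be the set of pairs $(p,q)$ such that $p+q-\xi$ lies on the same side of the unit sphere as $\xi$, while $p$ and $q$ lie on the other side. Define
\begin{equation}\label{eq:F}
F(\xi)=\frac1{16\pi^4}\iint_{\mathcal R(\xi)}\frac{|p-\xi|^{-4}-|p-\xi|^{-2}|q-\xi|^{-2}+|q-\xi|^{-4}}{\big((p-\xi)\cdot(q-\xi)\big)^2}\,dp\,dq .
\end{equation}
On $\mathcal R(\xi)$ the quantity
\begin{equation}\label{eq:den}
2(p-\xi)\cdot(q-\xi)=\xi^2+(p+q-\xi)^2-p^2-q^2
\end{equation}
has modulus at least $|\xi^2-1|$. Hence $F$ is finite, positive, radial and continuous for $|\xi|\ne1$. Clearly $F(\xi)\sim(9\pi^2)^{-1}|\xi|^{-8}$ at infinity. Put
\begin{equation}\label{eq:nu}
\nu(x,\xi)=\varphi(x)^{-1}F\big(\xi/\sqrt{\varphi(x)}\big).
\end{equation}
Let $\vol$ be the measure $2(2\pi)^{-3}dx\,d\xi$, so that $\vol\{\xi^2<\varphi\}=1$. For $t>0$ let
\[
\SM_+(t)=1+\vol\{\xi^2>\varphi(x),\ \nu>t\},\qquad \SM_-(t)=\vol\{\xi^2<\varphi(x),\ \nu<t\}.
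\]
Since $\varphi$ is strictly monotone and takes all positive values, the level sets of $\nu$ are null. Thus $\SM_+$ is a decreasing homeomorphism of $(0,\infty)$ onto $(1,\infty)$, and $\SM_-$ is an increasing homeomorphism onto $(0,1)$. By dominated convergence, as $t\to0$,
\begin{equation}\label{eq:alpha}
\SM_+(t)\sim\vol\Big\{\frac{\varphi(x)^3}{9\pi^2|\xi|^8}>t\Big\}=\alpha t^{-3/8},\qquad \alpha=\frac1{3\pi^{5/4}}\int_{\R^3}\varrho(x)^{3/4}dx .
\end{equation}

\begin{thm}\label{thm:compl}
Theorem \ref{thm:main} holds with $\Theta=\SM_-^{-1}$ on $(0,1)$, with $\Theta=\SM_+^{-1}$ on $(1,\infty)$, and with the constant $\alpha$ from \eqref{eq:alpha}.
\end{thm}

\begin{cor}\label{cor:main}
Let $Z\to\infty$.

\textup{(i)} If $k/Z\to\infty$, at any rate, then $\lambda_k\sim(\alpha Z^{1/2}/k)^{8/3}$.

\textup{(ii)} Uniformly in $M\ge(1+\eta)Z$,
\[
\sum_{k>M}\lambda_k\sim Z^{-1/3}\int_{M/Z}^\infty\Theta(s)\,ds .
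\]
This sum bounds the squared distance from $\psi$ to the span of the Slater determinants built from the first $M$ natural orbitals.
\end{cor}

Both parts follow at once from the theorem. For the last claim use $I-\Pi^{\otimes Z}\le\sum_j(I-\Pi)_j$, valid for any one-particle projection $\Pi$. So $1+\eta$ orbitals per electron approximate the whole many-body function $\psi$ in norm, with error $O(Z^{-1/6})$.

The proof also gives the local momentum distribution. Let $a(f)$ and $a^*(f)$ be the annihilation and creation operators on the Fock space $\bigoplus_n\CF_n$.

\begin{thm}\label{thm:local}
Let $x_0\ne0$ and $\hat g\in C_0^\infty(\R^3)$. Let $g_Z(x)=Zg\big(Z^{2/3}(x-Z^{-1/3}x_0)\big)$, with a fixed value of the spin. If $\xi^2>\varphi(x_0)$ on $\supp\hat g$, then
\[
\lim_{Z\to\infty}Z^{4/3}\|a(g_Z)\psi\|^2=(2\pi)^{-3}\int\nu(x_0,\xi)|\hat g(\xi)|^2d\xi .
\]
If $\xi^2<\varphi(x_0)$ on $\supp\hat g$, the same holds with $a^*(g_Z)$ in place of $a(g_Z)$.
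\end{thm}

\subsection{Factorization of $\BG$}
Let $a(x)$, $a^*(x)$ be the field operators, so that $a(f)=\int\bar f(x)a(x)dx$. Put
\[
\Psi_+(x)=a(x)\psi,\qquad\Psi_-(x)=a^*(x)\psi,\qquad\BPsi_\pm u=\int u(x)\Psi_\pm(x)\,dx .
\]
The kernel $\Psi_-$ is a vector-valued distribution. The operators $\BPsi_\pm$ are contractions into $\CF_{Z\mp1}$. For even $b$ the operator $\BPsi_\pm b(D)$ has the kernel $b(D)\Psi_\pm$. If $\BG_\pm=\BPsi_\pm^*\BPsi_\pm$, then $\BG_+=\BG$, and $\BG_-$ is the complex conjugate of $I-\BG$.

Let $K=\bigoplus_n\CH_n-E_Z$, and let
\[
\Phi(x)=\frac Z{|x|}-\sum_j\frac1{|x-x_j|}
\]
be the electric potential at $x$, viewed as a multiplication operator on the Fock space. Then
\begin{equation}\label{eq:comm}
[K,a^*(f)]=a^*(-\Delta f)-\int f(x)a^*(x)\Phi(x)\,dx .
\end{equation}
Since $K\psi=0$, this identity and its adjoint give
\begin{equation}\label{eq:eqs}
(K-\Delta_x)\Psi_+(x)=\Phi(x)a(x)\psi,\qquad (K+\Delta_x)\Psi_-(x)=-a^*(x)\Phi(x)\psi .
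\end{equation}

\section{Compact operators}\label{sect:compact}

We follow the conventions of \cite[Ch.~11]{BS}. The number of singular values of $T$ above $t$ is $n(t,T)$. For self-adjoint $T$ the dimension of the spectral subspace of $(t,\infty)$ is $n_+(t,T)$. The trace and Hilbert--Schmidt classes are $\BS_1$ and $\BS_2$.

Our operators depend on $Z$, and we measure them against a sequence $\SN=\SN_Z\to\infty$. Put
\[
\SG(T)=\inf\big\{t>0:\ \limsup_{Z\to\infty}\SN^{-1}n(t,T)\le t\big\}.
\]
By the inequalities of Ky Fan and Chebyshev,
\begin{equation}\label{eq:G}
\SG(T_1+T_2)\le\SG(T_1)+\SG(T_2),\qquad \SG(T)^{1+p}\le\limsup\SN^{-1}\|T\|_{\BS_p}^p,\quad p=1,2 .
\end{equation}
Moreover, if $\SG(T_1-T_2)<\tau$, then for large $Z$
\begin{equation}\label{eq:G2}
n(t+\tau,T_1)\le n(t,T_2)+\tau\SN ,
\end{equation}
and the same holds for $n_+$ when the operators are self-adjoint.

Below, $Q$ and $Q'$ are disjoint cubes with sides comparable to $s$, and $Ps\to\infty$. If the kernel of $T$ is bounded by $C\omega_P(x-x')$, then direct integration gives
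\begin{equation}\label{eq:cross}
\|\1_QT(1-\1_Q)\|_{\BS_2}^2=o\big((Ps)^3\big).
\end{equation}
In particular this applies to $\1_QT\1_{Q'}$. Writing $m$ as a product of two $L^2$-functions one finds
\begin{equation}\label{eq:S1}
\|\1_Qm(D/P)\1_Q\|_{\BS_1}\lesssim(Ps)^3\|m\|_{L^1}.
\end{equation}
We need Szeg\H o's theorem, see e.g. \cite{La}. The factor $2$ in it is due to spin.

\begin{prop}\label{prop:szego}
Let $m$ be real, continuous and compactly supported, and let $t>0$. Then all limit points of $(P^3|Q|)^{-1}n_+\big(t,\1_Qm(D/P)\1_Q\big)$ lie between $2(2\pi)^{-3}|\{m>t\}|$ and $2(2\pi)^{-3}|\{m\ge t\}|$.
\end{prop}

\begin{lem}\label{lem:rank}
Let $m\in C_0^\infty(\R^3)$ and $\tau>0$. For large $Ps$ the operator $m(D/P)\1_Q$ differs by $O((Ps)^{-M})$ in norm, for every $M$, from an operator of rank at most $2(2\pi)^{-3}P^3|Q|(|\supp m|+\tau)$.
\end{lem}

\begin{proof}
Take a slightly larger concentric cube, and a smooth $\chi$ supported in it and equal to $1$ on $Q$. Expand $\1_Qu$ in the Fourier basis $e_\zeta$ of the larger cube, and multiply the series by $\chi$. We have $\|m(D/P)\chi e_\zeta\|\lesssim\jap{s\dist(\zeta,P\supp m)}^{-M}$. It suffices to keep those $\zeta$ for which $\zeta/P$ lies in a small neighbourhood of $\supp m$.
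\end{proof}

\section{Screening. Bounds for the eigenfunction}\label{sect:screen}

\subsection{The screening inequality}
The next lemma is a many-body version of the Sommerfeld bound. For Thomas--Fermi and Hartree--Fock theory such bounds are in \cite{BrL} and \cite{Sol}, and the barrier argument below is a discrete form of the Keller--Osserman method. The lemma implies uniform bounds on the ionization energy from below and on the atomic radius from above. Questions of this type for the operator \eqref{eq:ham} are the subject of recent work on the ionization conjecture, see \cite{OAI}, and we claim no priority for these consequences. We give a self-contained proof of the form that we need.

\begin{lem}\label{lem:screen}
There are absolute constants $C_0,c_0>0$ such that on $\CF_{Z-1}$
\[
K-\Phi(x)\ge-v(x),\qquad v(x)=\min\big\{Z|x|^{-1},\ C_0(|x|^{-4}+|x|^{-2})\big\},
\]
for all $x\neq0$, and $K-\Phi(x)\ge c_0$ for all sufficiently large $|x|$, uniformly in $Z$.
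\end{lem}

\begin{proof}
\textit{Step 1.} For a finite set $Y\subset\R^3\setminus\{0\}$ place a classical charge $-1$ at each point of $Y$. Let $\CH_n(Y)$ be $\CH_n$ plus the Coulomb interactions of these charges with the nucleus, with the electrons and with each other. Let $e_n(Y)$ be the bottom of its spectrum on $\CF_n$. Define
\[
u(x)=\sup\big\{e_n(Y)-e_{n-1}(Y\cup\{x\}):\ n\ge1,\ x\notin Y\big\}.
\]
This is the largest gain from freezing one electron at $x$. Since $e_n(Y)\le e_{n-1}(Y)$, we have $u(x)\le Z/|x|$. On $\CF_{Z-1}$ we have $K-\Phi(x)=\CH_{Z-1}(\{x\})-E_Z\ge-u(x)$.

Fix $n$, $Y$ and a normalized $\phi\in\CF_{n-1}$ of finite kinetic energy. Put
\[
U(x')=e_n(Y)-\langle\phi,\CH_{n-1}(Y\cup\{x'\})\phi\rangle\le u(x').
\]
Let $s<|x|/2$, and let $\bar n$ be the mean number of electrons of $\phi$ in $B(x,s)$. By Newton's theorem,
\begin{equation}\label{eq:KO1}
\text{the mean of $U$ over the sphere $|x'-x|=2s$ is at least }\ U(x)+\frac{\bar n}{2s}.
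\end{equation}
We claim that also
\begin{equation}\label{eq:KO2}
U(x)\le C(1+\bar n)s^{-2}+\bar n\sup_{B(x,s)}u_+ .
\end{equation}
Take a smooth partition $\chi^2+\zeta^2=1$, with $\chi=1$ on $B(x,s/2)$ and $\supp\chi\subset B(x,s)$. For each set $S$ of electrons let $\phi_S=\prod_{j\in S}\chi(x_j)\prod_{j\notin S}\zeta(x_j)\phi$. By the IMS formula, the sum of the energies of the $\phi_S$ for $\CH_{n-1}(Y\cup\{x\})$ exceeds that of $\phi$ by at most $C\bar ns^{-2}$. In $\phi_S$ drop the kinetic energy of the electrons in $S$, and fix their spins and their positions $X_S$. What remains is an antisymmetric function of $n-1-|S|$ electrons, none of them in $B(x,s/2)$, with the Hamiltonian $\CH_{n-1-|S|}(Y\cup X_S\cup\{x\})$.

Now replace the classical charge at $x$ by an electron in an orbital which is radial about $x$ and supported in $B(x,s/2)$. The supports are disjoint, so antisymmetrization produces no exchange term. By Newton's theorem the attraction to the nucleus is unchanged, and no repulsion increases. The kinetic energy grows by $Cs^{-2}$. Thus the energy of the remaining function, per unit norm, is at least
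\[
e_{n-|S|}(Y\cup X_S)-Cs^{-2}\ \ge\ e_n(Y)-|S|\sup_{B(x,s)}u_+-Cs^{-2}.
\]
Here the definition of $u$ was used $|S|$ times. Since $\sum_S\|\phi_S\|^2=1$ and $\sum_S|S|\,\|\phi_S\|^2\le\bar n$, we obtain \eqref{eq:KO2}.

\textit{Step 2.} Let $\bar v=C_0(|x|^{-4}+|x|^{-2})$, and suppose that $h=\sup(u-\bar v)>0$. This number is finite because $u\le Z/|x|$. For $\tau<h/2$ choose $x,n,Y,\phi$ with $U(x)\ge\bar v(x)+h-\tau$. Then $|x|\le2Z/h$. Put $s=C_1\bar v(x)^{-1/2}$, with $C_1$ large. If $C_0$ is large compared to $C_1^2$, then $s\le|x|/100$ and $u\le2\bar v(x)+h$ on $B(x,s)$. If $\bar n\le1/4$, then \eqref{eq:KO2} gives
\[
\bar v(x)+h/2\le2CC_1^{-2}\bar v(x)+\bar v(x)/2+h/4,
\]
which is false. So $\bar n>1/4$. Now use \eqref{eq:KO1} and $U\le\bar v+h$. The mean of $\bar v$ over the sphere exceeds $\bar v(x)$ by at most $Cs^2\bar v(x)|x|^{-2}$. Therefore
\[
\frac{C_0^{1/2}}{8C_1|x|^2}\le\frac1{8s}\le\tau+\frac{CC_1^2}{|x|^2}.
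\]
For large $C_0$ this forces $|x|^{-2}\le\tau$, which is impossible for small $\tau$. Hence $u\le\bar v$.

\textit{Step 3.} Let $I=E_{Z-1}-E_Z$. For a normalized $\phi\in\CF_{Z-1}$ put $U(x)=I-\langle\phi,(K-\Phi(x))\phi\rangle$, so that $U\le I+\bar v$. If $\phi$ nearly minimizes $\CH_{Z-1}$, then the mean of $U$ over $|x|=r$ is at least $1/r$, up to an arbitrarily small error. Thus $I\ge r^{-1}-C_0(r^{-4}+r^{-2})$ for all $r$, and $I\ge2c_0$ for some $c_0>0$. For every $\phi$ the function $U$ is subharmonic for $x\ne0$, and $U\le Z/|x|$. By the maximum principle $U(x)\le(I+2C_0)/|x|$ for $|x|\ge1$. Hence $K-\Phi(x)\ge I-(I+2C_0)/|x|\ge c_0$ for large $|x|$.
\end{proof}

\subsection{Local particle numbers}
Define the local momentum
\[
\kappa(x)=\max\big\{1,\ |x|^{-1},\ \min\{(Z/|x|)^{1/2},|x|^{-2}\}\big\},\qquad d(x)=\min\{|x|,1\}.
\]
The function $1/\kappa$ has Lipschitz constant $2$. Also $d^{-1}\le\kappa\le d^{-2}$ and $v\lesssim\kappa^2$. Let $B_y$ be the ball of radius $1/(20\kappa(y))$ centred at $y$, and let $\sn_y$ be one plus the number of electrons in the concentric ball $3B_y$. Note that $\kappa$ is comparable to $\kappa(y)$ on $B(y,|y|/2)$.

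We use the weighted form of the eigenvalue equation, as in \cite{Ag} and \cite{Li84}. If $G$ is a bounded Lipschitz function on $\R^{3Z}$, then $\langle G\psi,(\CH_Z-E_Z)G\psi\rangle=\E|\nabla G|^2$. If $G$ is symmetric in $x_2,\dots,x_Z$, this reads
\begin{equation}\label{eq:ims}
\|\nabla_1(G\psi)\|^2+\big\langle G\psi,(K-\Phi(x_1))G\psi\big\rangle=\E|\nabla G|^2,
\end{equation}
where $K$ and $\Phi$ act on the remaining $Z-1$ electrons.

\begin{lem}\label{lem:mom}
For all $p\ge1$ and $y\ne0$, and some $c>0$,
\begin{equation}\label{eq:mom}
\E\,\sn_y^p\lesssim1,\qquad\int_{3B_y}\|\sn_y^p\nabla\Psi_+(x)\|^2dx\lesssim\kappa(y)^2,
\end{equation}
\begin{equation}\label{eq:decay}
\int e^{c|x|}\rho(x)\,dx\lesssim Z,\qquad\E\Big(\sum_j|x_j|\Big)^p\lesssim Z^{2p/3}.
\end{equation}
\end{lem}

\begin{proof}
Let $M_p=\sup_y\E\,\sn_y^p<\infty$. Take $\chi\in C_0^\infty(4B_y)$ equal to $1$ on $3B_y$, and put $\tilde\sn=1+\sum_j\chi(x_j)^2\ge\sn_y$. Apply \eqref{eq:ims} with $G=\chi(x_1)\tilde\sn^p$, use Lemma \ref{lem:screen}, and sum over the electrons. Since $4B_y$ is covered by a bounded number of balls $B_{y'}$, we get
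\begin{equation}\label{eq:kin}
\sum_j\|\1_{3B_y}(x_j)\tilde\sn^p\nabla_j\psi\|^2=\sum_j\|\1_{3B_y}(x_j)\nabla_j(\tilde\sn^p\psi)\|^2\lesssim\kappa(y)^2M_{2p+1}.
\end{equation}
The Neumann kinetic energy of $n$ fermions in $3B_y$ is at least $c\kappa(y)^2(n^{5/3}-C)$. The function $\tilde\sn^p\psi$ is antisymmetric, so \eqref{eq:kin} yields $M_{2p+5/3}\lesssim M_{2p+1}$. By H\"older's inequality $M_{2p+5/3}\lesssim1$. This and \eqref{eq:kin} prove \eqref{eq:mom}.

Next take $G=\chi(x_1)e^{c\min(|x_1|,T)/2}$, where $\chi$ cuts off to the region in which $K-\Phi\ge c_0$. For small $c$, letting $T\to\infty$ in \eqref{eq:ims} gives the first bound in \eqref{eq:decay}. By \eqref{eq:mom} and Minkowski's inequality, the electrons with $|x_j|\le C_p\log Z$ contribute to the $L^p$-norm of $\sum|x_j|$ at most $C\int_{|x|\le C_p\log Z}|x|\kappa^3dx\lesssim Z^{2/3}$. The others contribute $O(1)$ by the exponential bound.
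\end{proof}

\subsection{The smoothed potential}
Fix a radial Schwartz function $\theta\ge0$ with $\int\theta=1$ and with $\hat\theta$ supported in the unit ball. Let $\theta_L(x)=L^3\theta(Lx)$ and $w_L=|x|^{-1}-\theta_L*|x|^{-1}$. Newton's theorem gives
\[
0\le w_L(x)\lesssim|x|^{-1}\jap{Lx}^{-M}\ \text{ for all }M,\qquad \hat w_L(\xi)=4\pi|\xi|^{-2}\ \text{ for }|\xi|\ge L .
\]
Put $\Phi_L=\theta_L*\Phi$ and $W_L(x)=\sum_jw_L(x-x_j)$, so that
\begin{equation}\label{eq:split}
\Phi=\Phi_L+Zw_L-W_L .
\end{equation}

\begin{lem}\label{lem:field}
If $L\gtrsim\kappa(y)$, then $\sup_{2B_y}|\nabla\Phi_L|=O_*\big(Z^{2/3}d(y)^{-3}+L^2\big)$. The same is true if $\theta_L$ is replaced by the normalized indicator of a ball of radius $1/L$.
\end{lem}

\begin{proof}
Let $g=\theta_L*|x|^{-1}$. Then $|\nabla g|\lesssim\min\{|x|^{-2},L^2\}$ and $|\nabla^2g|\lesssim|x|^{-3}$. For $Z$ electrons we have $\Phi_L(x)=\sum_j\big(g(x)-g(x-x_j)\big)$. Therefore
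\[
\sup_{2B_y}|\nabla\Phi_L|\lesssim|y|^{-3}\sum_j|x_j|+L^2\sn_y+\sum_{x_j\in B(y,|y|/2)\setminus3B_y}|x_j-y|^{-2}.
\]
For $|y|\le1$ the $L^p$-norms of the last sum are $\lesssim\kappa(y)^3|y|\le Z^{2/3}|y|^{-3}$, by \eqref{eq:mom}. For $|y|\ge1$ this sum is $\lesssim\sum|x_j|$. Now use \eqref{eq:decay}. Adding or removing a particle changes the field by $O(L^2)$.
\end{proof}

Let $\CC(f)=\frac12\iint f(x)f(y)|x-y|^{-1}dx\,dy$. Let $\Sigma_Z$ be the sum of the negative eigenvalues of $-\Delta-\varphi_Z$, counted with spin. Both $E_Z$ and $\Sigma_Z-\CC(\varrho_Z)$ equal the Thomas--Fermi energy up to $O(Z^2)$, see \cite{SS}. We need only the consequence
\begin{equation}\label{eq:TF}
E_Z\le\Sigma_Z-\CC(\varrho_Z)+CZ^{13/6}.
\end{equation}

\begin{lem}\label{lem:TF}
\textup{(i)} If $Z^{1/3}y$ stays in a compact subset of $\R^3\setminus\{0\}$ and $L\gtrsim Z^{2/3}$, then $\Phi_L(y)-\varphi_Z(y)=O_*(Z^{4/3-1/18}+L)$.

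\textup{(ii)} $0\le E_Z-E_{Z+1}=o(Z^{4/3})$.
\end{lem}

\begin{proof}
Let $L_0=Z^{2/3}$, $\rho_\bx=\sum_j\theta_{L_0}(\cdot-x_j)$ and $\mathsf t=\CC(\rho_\bx-\varrho_Z)^{1/2}$. Let $n=Z$ or $n=Z+1$. By Newton's theorem the electronic repulsion is at least $\CC(\rho_\bx)-CZL_0$. Also $\|\varrho_Z*w_{L_0}\|_\infty\lesssim Z^{7/6}$, because $\varrho_Z\lesssim(Z/|x|)^{3/2}$. Expanding $\CC(\rho_\bx)$ around $\varrho_Z$ we get
\[
\CH_n\ge\Sigma_Z-\CC(\varrho_Z)+\mathsf t^2-CZ^{13/6}\ge E_n+\mathsf t^2-CZ^{13/6}.
\]
Further, $|\nabla\mathsf t|^2\lesssim ZL_0^3=Z^3$. In a ground state of $\CH_n$ the weighted identity with $G=\mathsf t^p$ now gives $\E\mathsf t^{2p+2}\lesssim Z^{13/6}\E\mathsf t^{2p}+Z^3\E\mathsf t^{2p-2}$. Hence $\E\mathsf t^p\lesssim Z^{13p/12}$ for all $p$.

By the Cauchy--Schwarz inequality for $\CC$, the mean of $(\rho_\bx-\varrho_Z)*|x|^{-1}$ over any ball of radius $s$ is $O(\mathsf ts^{-1/2})$. Near $y$ this function equals $\varphi_Z-\Phi_{L_0}$, up to the negligible term $Zw_{L_0}$. The gradient of $\varphi_Z-\Phi_{L_0}$ is $O_*(Z^{5/3})$ there, by Lemma \ref{lem:field}. So $\Phi_{L_0}(y)-\varphi_Z(y)=O_*(Z^{13/12}s^{-1/2}+sZ^{5/3})$. The choice $s=Z^{-7/18}$ gives (i) for $L=L_0$. For other $L$ use $|w_L-w_{L_0}|\lesssim L\jap{L_0x}^{-M}$ and \eqref{eq:mom}.

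For (ii) assume that $E_{Z+1}<E_Z$. Then $\CH_{Z+1}$ has a ground state, and we take expectations in it. Let $T\ge4$, and let $\chi$ be a cut-off to $T\le Z^{1/3}|x|\le2T$. On $\supp\chi$, the potential of the nucleus and the other electrons can only increase if these electrons are smeared by $\theta_{L_0}$ and then over balls of radius $Z^{-1/3}$. So it is at most $CT^{-4}Z^{4/3}+CZ^{1/6}\mathsf t+CZ^{1/3}$. The analogue of \eqref{eq:ims} with $G=\chi(x_1)$ gives
\[
(E_Z-E_{Z+1}-CT^{-4}Z^{4/3})\,\E\sum_j\chi(x_j)^2\lesssim Z\cdot Z^{5/4}.
\]
The bound on $\mathsf t$ shows that $\E\sum\chi(x_j)^2=\int\chi^2\varrho_Z+o(Z)\ge c_TZ$. Since $T$ is arbitrary, (ii) follows.
\end{proof}

\subsection{The short-range potential}
With $c$ as in \eqref{eq:decay} put
\[
\Ss(y)=\kappa(y)^6\Big(1+\frac{Z^{2/3}}{\kappa(y)^3d(y)^3}\Big)^{3/2}\min\{1,Ze^{-c|y|}\}^{1/8}.
\]

\begin{lem}\label{lem:J}
If $L\gtrsim\kappa(y)$ and $Ld(y)\gtrsim Z^{1/4}$, then
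\[
\int_{B_y}\|W_L(x)\Psi_+(x)\|^2dx\lesssim L^{-1}\kappa(y)^{-3}\Ss(y).
\]
\end{lem}

\begin{proof}
Write $\kappa=\kappa(y)$, $d=d(y)$. Take $\chi\in C_0^\infty(2B_y)$ equal to $1$ on $B_y$. We have $\|W_L\|_{L^2(B_y)}\lesssim L^{-1/2}\sm$, where $\sm=\sum_j\jap{L\dist(x_j,B_y)}^{-4}$. Here $\sm=O_*(1)$: for the electrons in $B(y,|y|/2)$ use \eqref{eq:mom}, and the others contribute at most $CZ(Ld)^{-4}$. Apply Agmon's inequality $\|f\|_\infty^2\lesssim\|f\|^{1/2}\|\Delta f\|^{3/2}$ in $x$ for each configuration, and then H\"older's inequality. For any $\CF_{Z-1}$-valued function $\phi$ this gives
\begin{equation}\label{eq:agmon}
\int_{B_y}\|W_L(x)\phi(x)\|^2dx\lesssim L^{-1}\|\sm^4\chi\phi\|_{L^2}^{1/2}\,\|\Delta(\chi\phi)\|_{L^2}^{3/2}.
\end{equation}
Let $\phi=\Psi_+$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:mom}, $\|\sm^4\chi\Psi_+\|^2\lesssim\min\{1,Ze^{-c|y|}\}^{1/2}$. It remains to show that
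\begin{equation}\label{eq:H2}
\|\Delta(\chi\Psi_+)\|_{L^2}\lesssim\kappa^2+Z^{2/3}\kappa^{-1}d^{-3}.
\end{equation}
Let $\bar\Phi(x)$ be the mean of $\Phi$ over the translate of $B_y$ centred at $x$. By Lemma \ref{lem:screen} the operator $K'=K-\bar\Phi(y)+C\kappa^2$ is non-negative. It commutes with $\Delta_x$, so by \eqref{eq:eqs} and \eqref{eq:mom}
\[
\|\Delta(\chi\Psi_+)\|\le\|(K'-\Delta)(\chi\Psi_+)\|\lesssim\kappa^2+\|\chi(\Phi-\bar\Phi)\Psi_+\|+\|\chi(\bar\Phi-\bar\Phi(y))\Psi_+\| .
\]
On $2B_y$ we have $0\le\bar\Phi(x)-\Phi(x)\le\sum_{x_j\in3B_y}|x-x_j|^{-1}$. So the second term is $\lesssim\kappa$ by Hardy's inequality and \eqref{eq:mom}. The third term is estimated by Lemma \ref{lem:field}. This proves \eqref{eq:H2}.
\end{proof}

\section{The pull-through estimate. High momenta and the outer region}\label{sect:pull}

From now on $\delta=1/300$, and $\La\ge Z$ is a large parameter. A quantity is called negligible if it is $O(\La^{-M})$ for every $M$. Put
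\[
J_+(x)=W_L(x)a(x)\psi,\qquad J_-(x)=a^*(x)W_L(x)\psi .
\]
We have $a^*(x)\Phi_L(x)=\Phi_L^-(x)a^*(x)$, where $\Phi_L^-$ differs from $\Phi_L^+:=\Phi_L$ by a constant of size $O(L)$. By \eqref{eq:split} the equations \eqref{eq:eqs} take the form
\begin{equation}\label{eq:eqs2}
\big(K\pm(-\Delta-\Phi_L^\pm)\big)\Psi_\pm=\mp J_\pm\pm Zw_L\Psi_\pm .
\end{equation}

\begin{lem}\label{lem:pull}
Fix a sign, a bounded rotation invariant open set $\CO$, and $b\in C_0^\infty(\CO)$. For every sufficiently small $\ell>0$ there is a radial $b_1\in C_0^\infty(\CO)$, equal to $1$ on $\supp b$, with the following property. Let $1\le P\le\La^{10}$, $L=\ell P$, $P|y|\ge2\La^\delta$, and $\CB=B(y,\La^\delta/P)$. Let $\mu$ be a real function of the configuration, bounded by a fixed power of $\La$, such that
\begin{itemize}
\item[(a)] $K\pm(\xi^2-\mu)\gtrsim P^2$ on $\CF_{Z\mp1}$ for all $\xi\in P\CO$;
\item[(b)] $\Phi_L^\pm(x)-\mu=O_*(\La^{-2\delta}P^2)$ for all $x\in\CB$.
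\end{itemize}
Put $\CL=K\pm(-\Delta-\mu)$ and $J'=b_1(D/P)J_\pm$. If $\Upsilon(x)$ and $\CL\Upsilon(x)$ are bounded by a fixed power of $\La$, then
\begin{equation}\label{eq:pull}
\|b(D/P)(\Psi_\pm-\Upsilon)(y)\|\lesssim P^{-2}\int_\CB\omega_P(x-y)\Big(\|(\CL\Upsilon\pm J')(x)\|+\La^{-\delta}\|J'(x)\|\Big)dx+\La^{-100}.
\end{equation}
\end{lem}

\begin{proof}
Let $m$ be a large integer, fixed below independently of $\La$. For small $\ell$ choose $b^{(0)}=b,b^{(1)},\dots,b^{(m)},b_1$ in $C_0^\infty(\CO)$ so that each function equals $1$ on the $2\ell$-neighbourhood of the support of the previous one. Put $\Psi_j=b^{(j)}(D/P)\Psi_\pm$. Let $R_j$ be the Fourier multiplier with the operator-valued symbol $b^{(j)}(\xi/P)\big(K\pm(\xi^2-\mu)\big)^{-1}$. By (a) and integration by parts, its convolution kernel has norm at most $C_MP\jap{Px}^{-M}$. For each configuration the Fourier transform of $\Phi_L^\pm-\mu$ is supported in $|\xi|\le\ell P$. Hence \eqref{eq:eqs2} gives
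\begin{equation}\label{eq:iter}
\Psi_j=\mp R_jJ'\pm R_j(\Phi_L^\pm-\mu)\Psi_{j+1}\pm ZR_jb_1(D/P)(w_L\Psi_\pm).
\end{equation}
Each vector $\Psi_j(x)$ has the form $a(f)\psi$ or $a^*(f)\psi$. So these vectors, as well as $J'(x)$ and $\Phi_L^\pm(x)$, are bounded by a fixed power of $\La$. The last term in \eqref{eq:iter} is negligible on $\CB$, because $\CB$ is at distance at least $\La^\delta/P$ from the origin.

For $x\in\CB$ let $\sm=\Phi^\pm_L(x)-\mu$. The part of $\Psi_{j+1}(x)$ on which $|\sm|>\La^{-\delta}P^2$ comes from the part of $\psi$ on which $\sm^*>\La^{-\delta}P^2$. By (b) and Chebyshev's inequality it is negligible. Thus, up to a negligible error,
\[
\|(\Phi_L^\pm(x)-\mu)\Psi_{j+1}(x)\|\le\La^{-\delta}P^2\|\Psi_{j+1}(x)\| .
\]
Iterate \eqref{eq:iter} $m$ times, starting from $\Psi_0(y)$. A chain of points that leaves $\CB$ has a step of length at least $\La^\delta/(mP)$, and it contributes negligibly. Each iteration gains a factor $C\La^{-\delta}$, and $\omega_P*\omega_P\lesssim\omega_P$. For $m$ large enough the final term is below $\La^{-100}$. Therefore
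\[
\|(\Psi_0\pm R_0J')(y)\|\lesssim\La^{-\delta}P^{-2}\int_\CB\omega_P(x-y)\|J'(x)\|dx+\La^{-100}.
\]
Since $b(D/P)\Upsilon=R_0\CL\Upsilon$, we obtain \eqref{eq:pull}.
\end{proof}

The constants in the lemma are uniform when $b$ ranges over a bounded subset of $C_0^\infty(\CO)$.

\begin{lem}\label{lem:tail}
There is $C_2$ such that if $C_2\kappa(y)\le P\le\La^9$ and $Pd(y)\gtrsim Z^{1/4}\La^{3\delta}$, then
\[
\int_{B_y}\big\|(1-\beta(D/P))\Psi_+(x)\big\|^2dx\lesssim\kappa(y)^{-3}\Ss(y)P^{-5}+\La^{-15}.
\]
\end{lem}

\begin{proof}
Let $b(\xi)=\beta(\xi/2)-\beta(\xi)$ and $\CO=\{1/2<|\xi|<5\}$. For $P'=2^jP\le\La^{10}$ and $y'\in B_y$ we apply Lemma \ref{lem:pull} at the point $y'$ and the scale $P'$, with $\mu=\Phi_L(y')$ and $\Upsilon=0$. By Lemma \ref{lem:screen} and $\theta\ge0$ we have $K-\mu\ge-(\theta_L*v)(y')\ge-C\kappa(y)^2$. This gives (a) if $C_2$ is large. By Lemma \ref{lem:field}, for $x\in\CB$,
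\[
\Phi_L(x)-\mu=O_*\Big(\La^\delta P'^2\big(Z^{2/3}(P'd)^{-3}+P'^{-1}\big)\Big)=O_*(\La^{-2\delta}P'^2),
\]
which is (b). Now square \eqref{eq:pull}, integrate over $y'\in B_y$, and use Lemma \ref{lem:J} on the balls $B_z$ that cover $B(y,d/2)$. The rest of $J_+$ contributes negligibly, since $\|J_+\|_{L^2(\R^3)}$ is bounded by a power of $Z$ by Hardy's inequality. We find
\[
\int_{B_y}\|b(D/P')\Psi_+\|^2\lesssim\kappa^{-3}\Ss P'^{-5}+\La^{-200}.
\]
Sum the square roots over $j$. The momenta above $\La^{10}$ contribute at most $CZ^3\La^{-20}$, because the kinetic energy of $\psi$ is at most $Z^3$.
\end{proof}

Let $\Omega_r=[-2^r,2^r]^3\setminus(-2^{-r},2^{-r})^3$ for $r=1,2,\dots$.

\begin{lem}\label{lem:outer}
Let $\La\ge Z^{4/3}$ and $\SN=Z^{1/2}\La^{3/8}$. Let $\chi_r$ be the indicator of the complement of $Z^{-1/3}\Omega_r$. Then $\SG(\La^{1/2}\BPsi_+\chi_r)\to0$ as $r\to\infty$.
\end{lem}

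\begin{proof}
The region $|x|\lesssim\La^{-2}$ contributes $O(\La^{-1})$ to $\int\rho=\|\BPsi_+\|_{\BS_2}^2$, by Hardy's inequality. So does the region $|x|\ge C\log\La$, by \eqref{eq:decay}. By \eqref{eq:G} both can be dropped. Split the remaining part $\mathcal X$ of $\supp\chi_r$ into cubes $Q$ with sides comparable to $d$. The functions $\kappa$, $d$ and $\Ss$ vary by bounded factors on each cube. Put
\[
P_Q=C\kappa+Z^{1/4}\La^{3\delta}d^{-1}+(\La\Ss)^{1/8},\qquad \1_Q=\beta(D/P_Q)\1_Q+(1-\beta(D/P_Q))\1_Q .
\]
By Lemma \ref{lem:rank} the sum of the first terms has rank at most $C\sum|Q|P_Q^3$, up to a negligible error. By Lemma \ref{lem:tail} the sum of the second terms, multiplied by $\La^{1/2}\BPsi_+$, has squared $\BS_2$-norm at most
\[
C\La\sum_Q|Q|\,\Ss P_Q^{-5}+O(1)\le C\sum_Q|Q|P_Q^3+O(1).
\]
It remains to estimate
\[
\sum_Q|Q|P_Q^3\lesssim\int_{\mathcal X}\kappa^3+Z^{3/4}\La^{9\delta}\log^3\La+\La^{3/8}\int_{\mathcal X}\Ss^{3/8}.
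\]
Let $o_r(1)$ denote numbers which tend to zero as $r\to\infty$. By scaling, the first integral is at most $o_r(1)Z+C\log^3\La$. The second term is $o(\SN)$. Since $\kappa\le d^{-2}$,
\[
\Ss^{3/8}\lesssim\big(\kappa^{9/4}+Z^{3/8}d^{-45/16}\big)\min\{1,Ze^{-c|x|}\}^{3/64}.
\]
Hence $\int_{\mathcal X}\Ss^{3/8}\le o_r(1)Z^{1/2}+CZ^{3/8}\log^3Z$. As $\SN\ge Z$, the total is $(o_r(1)+o(1))\SN$.
\end{proof}

\section{The model operator}\label{sect:model}

\subsection{Rescaling}
Put $\eps=Z^{-2/3}$ and $\hbar=Z^{-1/3}$. We now measure lengths in units of $Z^{-2/3}$ and energies in units of $Z^{4/3}$, keeping the same letters. All Coulomb terms acquire the factor $\eps$, so that $\Phi=\Phi_L+\eps Zw_L-\eps W_L$, and $J_\pm$ enters \eqref{eq:eqs2} with the factor $\eps$. We consider points $y$ for which $\hbar y$ stays in a compact subset of $\R^3\setminus\{0\}$. There $\kappa$ and $\Ss$ are of order one, and we may use unit balls in place of $B_y$. The local Fermi sea at $y$ is the ball $\xi^2<\varphi(\hbar y)$.

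We treat two regimes together.
\begin{itemize}
\item[(I)] $P=1$, with either sign. We put $\sk(x)=\varphi(x)^{1/2}$, and $\nu$ is given by \eqref{eq:nu}.
\item[(II)] $P=P_Z\to\infty$ at an arbitrary rate, with the sign $+$. We put $\sk(x)=0$, and we redefine $\nu(x,\xi)=\varphi(x)^3/(9\pi^2|\xi|^8)$.
\end{itemize}
In both regimes
\[
\La=\eps^{-2}P^8,\qquad\SN=Z^{1/2}\La^{3/8}=ZP^3 .
\]
Suppose that $\pm(|\xi|-\sk(x_0))>0$ on the closure of $\CO$, and that $\hbar y$ is close to $x_0$. Then Lemma \ref{lem:pull} applies with the constant $\mu=\varphi(\hbar y)$. Indeed, (a) holds because $K\ge0$ on $\CF_{Z-1}$ and $K\ge-o(1)$ on $\CF_{Z+1}$, by Lemma \ref{lem:TF}(ii). Condition (b) holds because, by Lemma \ref{lem:TF}(i),
\[
\Phi_L^\pm(x)-\varphi(\hbar y)=O_*(Z^{-1/18}+\eps P+\hbar\La^\delta)\quad\text{on }\CB .
\]
With $J'=b_1(D/P)J_\pm$, the estimate \eqref{eq:pull} becomes
\begin{equation}\label{eq:pull2}
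\|b(D/P)(\Psi_\pm-\eps\Upsilon)(y)\|\lesssim\frac\eps{P^2}\int_\CB\omega_P(x-y)\big(\|\CL\Upsilon\pm J'\|+\La^{-\delta}\|J'\|\big)dx+\La^{-100}.
\end{equation}
Lemma \ref{lem:tail} applies to all $P'$ with $C\le P'\le\La^8$ and $P'\gtrsim P$. It gives
\begin{equation}\label{eq:tail2}
\int_{B(y,1)}\|(1-\beta(D/P'))\Psi_+\|^2\lesssim\eps^2P'^{-5}+\La^{-15}.
\end{equation}

\subsection{The local Fermi gas}
Let $\varpi(z)=\jap{z-y}^{-4}$ and $\sm=1+\sum_j\varpi(x_j)$. By \eqref{eq:mom}, $\sm=O_*(1)$. For a function $\mathsf w\ge0$ of the configuration, let $\mathsf w'$ be its supremum after adding or removing one particle. Then
\begin{equation}\label{eq:C1}
\Big\|\mathsf w\int a^*(z)\phi(z)dz\Big\|^2\le\int\varpi^{-1}\|\mathsf w'\sm^{1/2}\phi(z)\|^2dz,\qquad
\int\varpi\|\mathsf w\,a(z)\phi\|^2dz\le\|\mathsf w'\sm^{1/2}\phi\|^2 .
\end{equation}
For the first bound write the $n$-particle component of $\int a^*(z)\phi(z)dz$ as a sum of $n$ terms, and apply the Cauchy--Schwarz inequality with the weights $\varpi(x_j)$. The second bound is immediate from the definition of $a(z)$.

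We write $a^\sharp$ for $a$ or $a^*$, and a subscript $y$ denotes translation by $y$. We record two consequences of \eqref{eq:C1}.

First, call $B=\int\mathsf j(z_1,z_2,z_3)a^*(z_1)a^\sharp(z_2)a(z_3)dz$ a \emph{cubic operator} if the kernel $\mathsf j\prod_i\jap{z_i}^2$ is square integrable. Then
\begin{equation}\label{eq:cubic}
\|B_y\psi\|\lesssim\Big\|\mathsf j\prod_i\jap{z_i}^2\Big\|_{L^2}.
\end{equation}

Second, let $g=P'^{3/2}g_0(P'\cdot)$, where $g_0$ is a fixed Schwartz function and $P'\ge1$. Let $\phi$ be $\psi$ multiplied by at most two operators $a^\sharp(f_y)$ with fixed Schwartz functions $f$. Then, with $\mu=\varphi(\hbar y)$,
\begin{equation}\label{eq:dyn}
\big\|\big([K,a^*(g_y)]-a^*((-\Delta-\mu)g_y)\big)\phi\big\|\lesssim Z^{-1/18}+\eps P',
\end{equation}
and the same holds for the adjoint operator. Indeed, by \eqref{eq:comm} and \eqref{eq:C1} it suffices to bound $\|\varpi^{-1/2}g_y(\Phi-\mu)\|_{L^2(dz)}$ in the sense of $O_*$. Write $\Phi=\Phi_1+\eps Zw_1-\eps W_1$. The term $\Phi_1-\mu$ gives $O_*(Z^{-1/18})$ by Lemma \ref{lem:TF}(i). The nuclear term is smaller than any power of $1/Z$. The last term gives at most $C\eps P'\sm$.

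\begin{lem}\label{lem:gas}
\textup{(i)} Let $\hat g\in C_0^\infty$, and let $\hbar y$ be close to $x_0$. If $\supp\hat g$ lies outside the closed Fermi ball at $x_0$, then $\|a(g_y)\psi\|\lesssim\eps$. If it lies inside the open ball, then $\|a^*(g_y)\psi\|\lesssim\eps$.

\textup{(ii)} Let $B$ be a cubic operator and $\hbar y\to x$. Then $\|B_y\psi\|\to\|B\Omega_x\|$, where $\Omega_x$ is the state of the free Fermi gas with the Fermi sea $\xi^2<\varphi(x)$.
\end{lem}

\begin{proof}
(i) In regime (I) we have $\|J'(x)\|\lesssim1$ by \eqref{eq:C1}, because $w_L$ is square integrable and decays rapidly. Apply \eqref{eq:pull2} with $\Upsilon=0$.

(ii) Let $B$ be a finite sum of products of operators $a^\sharp(f)$, where each $\hat f\in C_0^\infty$ is supported on one side of the Fermi sphere. In $B^*B$ move to the right the factors which annihilate $\Omega_x$. The constant term is $\|B\Omega_x\|^2$, and all other terms have expectation $O(\eps)$ by (i). Such functions $f$ are dense in $L^2$, and $\|a^\sharp(f)\|=\|f\|$. So the claim holds for all finite sums of products. The general case follows from \eqref{eq:cubic}, which also holds with $\Omega_x$ in place of $\psi$.
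\end{proof}

Next we smooth the annihilation operators in $J_\pm$. Let $\tilde a=\beta(D/C_3)a$, where $C_3$ is so large that \eqref{eq:tail2} applies in regime (I), and that $\beta(\xi/C_3)=1$ near all the Fermi balls involved. The operators $\tilde a(x)$ are bounded and smooth in $x$. Put
\[
\tilde J_+(x)=\int w_L(x-z)a^*(z)\tilde a(z)\tilde a(x)\psi\,dz,\qquad \tilde J_-(x)=\int w_L(x-z)a^*(x)a^*(z)\tilde a(z)\psi\,dz .
\]
The same formulas with $a$ in place of $\tilde a$ give $J_\pm$.

\begin{lem}\label{lem:smooth}
In both regimes, uniformly in $y$,
\[
\int_{B(y,1)}\|J'\|^2\lesssim P^{-1},\qquad\int_{B(y,1)}\|J'-b_1(D/P)\tilde J_\pm\|^2=o(P^{-1}).
\]
\end{lem}

\begin{proof}
For the sign $+$ the first bound follows from Lemma \ref{lem:J}, and for the sign $-$ it was noted above. Let $\phi=(a-\tilde a)\psi$. By \eqref{eq:tail2} with $P=1$ we have $\int_{B(y,2)}\|\phi\|^2\to0$. By \eqref{eq:C1} the integrals $\int_{B(y,2)}\|\sm^p\phi\|^2$ are bounded for all $p$. By the Cauchy--Schwarz inequality they also tend to zero.

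In $J_+$ first replace $a(x)$ by $\tilde a(x)$. The error is $W_L(x)\phi(x)$. By \eqref{eq:agmon} and \eqref{eq:H2} its squared $L^2$-norm on a unit ball is $o(P^{-1})$. Next replace $a(z)$ by $\tilde a(z)$. By \eqref{eq:C1} the squared norm of the error at $x$ is at most
\[
C\int\jap{x-z}^Cw_L(x-z)^2\|\sm\phi(z)\|^2dz .
\]
Since $\int\jap x^Cw_L^2\lesssim P^{-1}$, integration over a unit ball again gives $o(P^{-1})$. For $J_-$ only the second replacement is needed, and one applies \eqref{eq:C1} twice after convolving with the kernel of $b_1(D)$.
\end{proof}

\subsection{The cubic approximation}
An \emph{excitation operator} at $x_0$ is a pair $A=(A^\uparrow,A^\downarrow)$ of finite sums of products
\[
a^*(g)a(f)a(f')\quad\text{for the sign }+,\qquad a^*(g)a^*(g')a(f)\quad\text{for the sign }-.
\]
Here $\hat g,\hat g'\in C_0^\infty$ are supported outside the closed Fermi ball at $x_0$, and $\hat f,\hat f'\in C_0^\infty$ are supported inside the open ball. In regime (I) all these functions are independent of $Z$. In regime (II) each component is a single product, with $f,f'$ fixed and $g=P^{-1}g_0(P\cdot)$, where $\hat g_0\in C_0^\infty(\R^3\setminus\{0\})$ is fixed. The kernel $\langle A^\sigma_x\Omega_{x_0},A^{\sigma'}_{x'}\Omega_{x_0}\rangle$ depends only on $x-x'$. Let $m_A$ be the $2\times2$ matrix symbol of the corresponding Fourier multiplier.

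\begin{lem}\label{lem:model}
Let $x_0\ne0$ and $\tau>0$, and let $b\in C_0^\infty$ be supported in $\{\pm(|\xi|-\sk(x_0))>0\}$. There are a neighbourhood $U$ of $x_0$ and an excitation operator $A$ at $x_0$ such that for large $Z$ and all $y\in\hbar^{-1}U$
\begin{equation}\label{eq:mod1}
\int_{B(y,1)}\big\|b(D/P)(\Psi_\pm-\eps\Upsilon)\big\|^2\le\tau\eps^2P^{-5},\qquad\Upsilon(x)=A_x\psi,
\end{equation}
\begin{equation}\label{eq:mod2}
\int|b(\xi)|^2\,\big|P^8m_A(P\xi)-\nu(x_0,\xi)I\big|\,d\xi\le\tau .
\end{equation}
In regime \textup{(I)} the integrand in \eqref{eq:mod1} is at most $\tau\eps^2$ at $y$.
\end{lem}

\begin{proof}
Choose $\CO$ at a positive distance from the sphere $|\xi|=\sk(x_0)$, and take $\ell$ smaller than this distance. By \eqref{eq:pull2} and Lemma \ref{lem:smooth}, the bound \eqref{eq:mod1} and its pointwise version follow if, for $\hbar x$ near $x_0$,
\begin{equation}\label{eq:res}
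\|\CL\Upsilon(x)\pm b_1(D/P)\tilde J_\pm(x)\|\le\tau'P^{-1/2}
\end{equation}
with a sufficiently small $\tau'$. Write $k=\varphi(x_0)^{1/2}$.

\textit{Regime \textup{(I)}, sign $+$.} The vector $b_1(D)\tilde J_+(x)$ equals $B_x\psi$ for a cubic operator $B$. In terms of the operators $\hat a(p)=(2\pi)^{-3/2}\int e^{-ipz}a(z)dz$, and with $\xi=p+q-\zeta$,
\[
B^\sigma=(2\pi)^{-9/2}\sum_{\sigma'}\int b_1(\xi)\hat w_L(\xi-p)\beta\Big(\frac p{C_3}\Big)\beta\Big(\frac q{C_3}\Big)\,\hat a^*_{\sigma'}(\zeta)\hat a_{\sigma'}(q)\hat a_\sigma(p)\,d\zeta\,dp\,dq .
\]
Let $\mathsf j$ be the restriction of this kernel to the region $|p|,|q|<k<|\zeta|$, antisymmetrized in the two annihilated variables. There $\hat w_L(\xi-p)=4\pi|\xi-p|^{-2}$, and the factors $\beta$ equal $1$. Also, the function $e=\zeta^2+\xi^2-p^2-q^2$ is bounded below by a positive constant on $\supp\mathsf j$. Put $\mathsf t_0=-\mathsf j/e$. By density we can choose an excitation operator $A$ whose antisymmetrized kernel $\mathsf t$ makes $\|(1+|e|)(\mathsf t-\mathsf t_0)\|_{L^2}$ as small as we wish.

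Since $K\psi=0$, we have $KA_x\psi=[K,A_x]\psi$. Apply \eqref{eq:dyn} to each of the three factors. The constants $\mu$ cancel, and we find $\CL\Upsilon(x)=A'_x\psi+o(1)$, where $A'$ has the kernel $e\mathsf t$. By Lemma \ref{lem:gas}(ii) it now suffices to estimate $(A'+B)\Omega_{x'}$ for $x'$ near $x_0$. This vector has a one-particle part and a three-particle part. The one-particle part comes from the contractions in $B$. By momentum conservation they give an operator $a(u)$ with $\supp\hat u\subset\supp b_1$, which annihilates $\Omega_{x'}$. The norm of the three-particle part is continuous in $x'$, and at $x'=x_0$ it is at most $C\|e\mathsf t+\mathsf j\|_{L^2}$. This proves \eqref{eq:res}.

By Wick's theorem the symbol associated with $\mathsf t_0$ is the scalar
\begin{equation}\label{eq:symb}
b_1(\xi)^2\frac{(4\pi)^2}{(2\pi)^6}\iint_{|p|,|q|<k<|p+q-\xi|}\frac{2|\xi-p|^{-4}-|\xi-p|^{-2}|\xi-q|^{-2}}{e^2}\,dp\,dq .
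\end{equation}
The factor $2$ is the spin sum in the direct term. By \eqref{eq:den} and scaling, \eqref{eq:symb} equals $b_1(\xi)^2k^{-2}F(\xi/k)=b_1^2\nu(x_0,\xi)$. The symbol is obtained by integrating a quadratic expression in $\mathsf t$ at fixed $\xi$. So it depends continuously in $L^1$ on $\mathsf t\in L^2$, and \eqref{eq:mod2} follows.

\textit{Regime \textup{(I)}, sign $-$.} Now $B$ contains $\hat a^*(p)\hat a^*(q)\hat a(\zeta)$, with the coefficient $b_1(\xi)\hat w_L(\xi-p)\beta(\zeta/C_3)$. We restrict it to $|\zeta|<k<|p|,|q|$. The restriction $\mathsf j$ is in $L^2$, because $\hat w_L\in L^2$. Take $e=p^2+q^2-\zeta^2-\xi^2$ and $\mathsf t_0=\mathsf j/e$. The contractions give an operator $a^*(u)$ with $\hat u$ supported inside the Fermi sea. The rest of the argument is unchanged, and \eqref{eq:symb} holds with the inequalities reversed.

\textit{Regime \textup{(II)}.} The vector $b_1(D/P)\tilde J_+(x)$ is an integral of $w_L(x'-z)a^*(z)\tilde a(z)\tilde a(x')\psi$ over $z$ and $x'$, against the kernel of $b_1(D/P)$. Replace $\tilde a(z)\tilde a(x')$ by $\tilde a(x)\tilde a(x)$. By \eqref{eq:C1} and the smoothness of $\tilde a$, the error is $O(P^{-3/2})$. Since $\tilde a_\sigma(x)^2=0$, only the spin $\bar\sigma$ opposite to $\sigma$ survives:
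\[
b_1(D/P)\tilde J^\sigma_+(x)=a^*_{\bar\sigma}(h_x)\tilde a_{\bar\sigma}(x)\tilde a_\sigma(x)\psi+O(P^{-3/2}),\qquad\hat h(\xi)=4\pi b_1(\xi/P)|\xi|^{-2}.
\]
Here $\|h\|\lesssim P^{-1/2}$. Take a real radial $\hat f\in C_0^\infty(\{|\xi|<k\})$ which is close in $L^2$ to the indicator of this ball. Then $\tilde a(x)-a(f_x)$ is the sum of an operator of small norm and an operator to which Lemma \ref{lem:gas}(i) applies. So we may replace $\tilde a(x)$ by $a(f_x)$, with an error at most $\tau'P^{-1/2}/2$. Put
\[
A^\sigma=-a^*_{\bar\sigma}(g)a_{\bar\sigma}(f)a_\sigma(f),\qquad\hat g(\xi)=2\pi b_1(\xi/P)|\xi|^{-4},
\]
so that $-2\Delta g=h$ and $\|g\|\lesssim P^{-5/2}$. In $\CL\Upsilon(x)$ both $K$ and $-\Delta_x$ produce a term with $-\Delta g$. By \eqref{eq:dyn} all other terms are $O(P^{-3/2})$. This proves \eqref{eq:res}.

The symbol $m_A$ is scalar. It is the convolution of $|\hat g|^2$ with a fixed compactly supported function of integral $\|f\|^4$. So $P^8m_A(P\xi)\to4\pi^2b_1(\xi)^2|\xi|^{-8}\|f\|^4$ in $L^1$. Since $\|f\|^2$ is close to $k^3/(6\pi^2)$, this gives \eqref{eq:mod2}.
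\end{proof}

\begin{lem}\label{lem:gram}
Let $A$ and $A'$ be excitation operators of the same sign at $x_0$ and $x_0'$, and let $U,U'$ be sufficiently small neighbourhoods of these points. For $x\in\hbar^{-1}U$ and $x'\in\hbar^{-1}U'$,
\[
\langle A_x\psi,A'_{x'}\psi\rangle=c(x-x')+r(x,x'),\qquad P^8|c|\lesssim\omega_P,\qquad P^{16}\iint|r|^2=o(\SN).
\]
If $A=A'$, then $c$ is the kernel of $m_A(D)$. Moreover, $P^8\int_{\hbar^{-1}U}\|\BPsi_\pm^*A_x\psi\|^2dx=o(\SN)$.
\end{lem}

\begin{proof}
The three factors in each product anticommute. In $A_x^*A'_{x'}$ move the factors of $A_x^*$ to the right. Let $c$ be the fully contracted term. It has the stated bound. Every other term has a factor of $A_x^*$ at the right end and a factor of $A'_{x'}$ at the left end. In regime (I), Lemma \ref{lem:gas}(i) therefore gives $|r|\lesssim\eps^2$. The domain of integration has volume $O(Z^2)$, and $Z^2\eps^4\to0$.

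In regime (II) the factor containing $g$ can be contracted only with the one containing the corresponding function $g'$ of $A'$. Hence
\[
|r(x,x')|\lesssim\eps^2|\langle g_x,g'_{x'}\rangle|+\|a(g_x)\psi\|\,\|a(g'_{x'})\psi\| .
\]
By \eqref{eq:tail2}, $P^8\int_{\hbar^{-1}U}\|a(g_x)\psi\|^2dx\lesssim\eps^2Z$. Thus $P^{16}\iint|r|^2\lesssim\eps^4\SN+\eps^4Z^2$.

For the last claim take the sign $+$. The operators $a(\bar u)$ and $a(g_x)$ anticommute, so
\[
|\langle a(\bar u)\psi,a^*(g_x)a(f_x)a(f'_x)\psi\rangle|\lesssim\|u\|\,\|a(g_x)\psi\| .
\]
Hence the integral in question, multiplied by $P^8$, is $O(\eps^2Z)$. For the sign $-$ argue in the same way with $a^*(u)$ and $a^*(f_x)$.
\end{proof}

\section{Proof of Theorems \ref{thm:local} and \ref{thm:compl}}\label{sect:proofs}

\begin{proof}[Proof of Theorem \ref{thm:local}]
After rescaling, the vector in question is a spin component of $(b(D)\Psi_\pm)(y)$, where $y=x_0/\hbar$ and $|b(\xi)|=|\hat g(\pm\xi)|$. By Lemma \ref{lem:model} it differs from $\eps b(D)\Upsilon(y)$ by at most $\tau^{1/2}\eps$. By Lemma \ref{lem:gas}(ii) and \eqref{eq:mod2}, the squared norm of that component of $b(D)\Upsilon(y)$ tends to $(2\pi)^{-3}\int|b|^2\nu\,d\xi+O(\tau)$. It remains to let $\tau\to0$.
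\end{proof}

\subsection{Compression to the bulk}
Fix $r$ and a small $\eta>0$. Let $\vartheta$ be smooth, with $0\le\vartheta\le1$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $x\in\Omega_r$ put
\[
b(x,\xi)=\vartheta\big(\pm(|\xi|-\sk(x))/\eta\big)\beta(\eta\xi).
\]
Given $\tau>0$, apply Lemma \ref{lem:model} with $b(x_0,\cdot)$ at each $x_0\in\Omega_r$. We take the neighbourhoods of diameter at most $\tau$, and so small that Lemma \ref{lem:gram} applies. By compactness, $\Omega_r$ splits into finitely many cubes, the closure of each lying in one of the neighbourhoods. Let $Q_i$ and $U_i$ be these cubes and neighbourhoods, dilated by $\hbar^{-1}$. Let $x_i$ and $A_i$ be the associated points and excitation operators, and put $b_i=b(x_i,\cdot)$, $\nu_i=\nu(x_i,\cdot)$. Define
\[
\SB=\sum_ib_i(D/P)\1_{Q_i},\qquad T=\La^{1/2}\BPsi_\pm\SB .
\]
Below, $o_\tau(1)$ tends to zero as $\tau\to0$ with $r$ and $\eta$ fixed.

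\begin{lem}\label{lem:central}
We have
\[
\SG\Big(T^*T-\sum_i\1_{Q_i}(b_i^2\nu_i)(D/P)\1_{Q_i}\Big)=o_\tau(1),\qquad\SG\big(T^*\BPsi_\pm\BPsi_\pm^*T\big)=o_\tau(1),
\]
and $\SG\big(\SB^*\SB-\sum_i\1_{Q_i}b_i^2(D/P)\1_{Q_i}\big)=0$.
\end{lem}

\begin{proof}
The last claim follows from \eqref{eq:cross}. Let $\mathbf A_iu=\int_{U_i}u(x)(A_i)_x\psi\,dx$, and put
\[
T'=P^4\sum_i\mathbf A_i\,b_i(D/P)\1_{Q_i}.
\]
The operator $(1-\1_{U_i})b_i(D/P)\1_{Q_i}$ is negligible. The cubes are disjoint and have total volume $O(Z)$. Hence \eqref{eq:mod1} gives $\|T-T'\|_{\BS_2}^2\lesssim\tau\SN$. By \eqref{eq:pull2} with $\Upsilon=0$ and Lemma \ref{lem:smooth}, $\|T\|_{\BS_2}^2\lesssim\SN$, with a constant independent of $\tau$. Thus $\|T^*T-T'^*T'\|_{\BS_1}\lesssim\tau^{1/2}\SN$.

Now compute $T'^*T'$ by Lemma \ref{lem:gram}. The terms with $r(x,x')$ have squared $\BS_2$-norm $o(\SN)$. By \eqref{eq:cross}, so do the terms with $c(x-x')$ that join different cubes. By \eqref{eq:mod2} and \eqref{eq:S1}, the remaining terms differ from $\sum_i\1_{Q_i}(b_i^2\nu_i)(D/P)\1_{Q_i}$ by $O(\tau\SN)$ in trace norm. The first claim follows from \eqref{eq:G}. Finally, $\|\BPsi_\pm^*T'\|_{\BS_2}^2=o(\SN)$ by Lemma \ref{lem:gram}. So $\|\BPsi_\pm^*T\|^2_{\BS_2}\lesssim\tau\SN$, which gives the second claim.
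\end{proof}

\subsection{Proof of Theorem \ref{thm:compl}}
For $t>0$ let
\[
\CV_\pm(t)=\vol\big\{\pm(|\xi|-\sk(x))>0,\ \nu(x,\xi)>t\big\}.
\]
In regime (I) we have $\CV_+=\SM_+-1$ and $\CV_-=1-\SM_-$. In regime (II) we have $\CV_+(t)=\alpha t^{-3/8}$.

\textit{Step 1: lower bounds.} The positive spectrum of $\BG_\pm-2\BG_\pm^2-t/\La$ comes from eigenvalues of $\BG_\pm$ in $(t/\La,1/2)$. So the number of these eigenvalues is at least $n_+(0,X)$, where
\[
X=\SB^*\big(\La\BG_\pm-2\La\BG_\pm^2-t\big)\SB=T^*T-2T^*\BPsi_\pm\BPsi_\pm^*T-t\SB^*\SB .
\]
By Lemma \ref{lem:central}, $X$ is within $\SG$-distance $o_\tau(1)$ of the direct sum of the operators $\1_{Q_i}\big(b_i^2(\nu_i-t)\big)(D/P)\1_{Q_i}$. Apply \eqref{eq:G2} and Proposition \ref{prop:szego}, and let $\tau\to0$. The frozen symbols converge uniformly, so
\[
\liminf\SN^{-1}n_+(0,X)\ge\vol\{x\in\Omega_r,\ b^2(\nu-t)>0\}-o_\tau(1).
\]
Letting $\eta\to0$ and $r\to\infty$ we obtain
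\begin{equation}\label{eq:low1}
\#\{\text{eigenvalues of }\BG_\pm\text{ in }(t/\La,1/2)\}\ge(\CV_\pm(t)-o(1))\SN .
\end{equation}
The same argument with $X=\SB^*(t-\La\BG_-)\SB$ shows that in regime (I)
\begin{equation}\label{eq:low2}
\#\{k:\ 1-\lambda_k<t\eps^2\}\ge(\SM_-(t)-o(1))Z .
\end{equation}

\textit{Step 2: eigenvalues near one.} Since $\SM_-(t)\to1$ as $t\to\infty$, the bound \eqref{eq:low2} shows that $(1-o(1))Z$ eigenvalues of $\BG$ are equal to $1-o(1)$. As $\tr\BG=Z$, it follows that
\begin{equation}\label{eq:half}
\#\{k:\ \lambda_k>1/2\}=(1+o(1))Z .
\end{equation}
The bound \eqref{eq:low1} with the sign $-$ and the bound \eqref{eq:low2} count disjoint parts of this set. Since $\CV_-+\SM_-=1$, both are asymptotic equalities. Thus
\begin{equation}\label{eq:count1}
Z^{-1}\#\{k:\ 1-\lambda_k<tZ^{-4/3}\}\to\SM_-(t).
\end{equation}

\textit{Step 3: small eigenvalues.} Let $V=\vol\{|\xi|<\sk(x)\}$, so that $V=1$ in regime (I) and $V=0$ in regime (II). By \eqref{eq:low1} and \eqref{eq:half},
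\[
\liminf\SN^{-1}n(t/\La,\BG)\ge V+\CV_+(t).
\]
For the opposite bound write $1=b_i+\beta_i+(1-\beta(\eta\xi))$, where $\beta_i\in C_0^\infty$ is supported in $|\xi|\le\sk(x_i)+2\eta$. Accordingly, $\La^{1/2}\BPsi_+=T+T_1+T_2+T_3$, where
\[
T_1=\La^{1/2}\BPsi_+\sum_i\beta_i(D/P)\1_{Q_i},\qquad T_2=\La^{1/2}\BPsi_+\big(1-\beta(\eta D/P)\big)\sum_i\1_{Q_i},
\]
and $T_3$ is the operator from Lemma \ref{lem:outer}. That lemma gives $\SG(T_3)\to0$ as $r\to\infty$. By \eqref{eq:tail2}, $\|T_2\|_{\BS_2}^2\le C_r\eta^5\SN+o(\SN)$. By Lemma \ref{lem:rank}, $T_1$ has rank at most $(V+C_r\eta+o_\tau(1))\SN$, up to a negligible error. By Lemma \ref{lem:central} and Proposition \ref{prop:szego}, for every $t'<t$,
\[
\limsup\SN^{-1}n(t',T^*T)\le\CV_+(t')+o_\tau(1).
\]
Apply Ky Fan's inequality, and let first $\tau\to0$, then $\eta\to0$, and then $r\to\infty$. Since $\CV_+$ is continuous, we conclude that
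\begin{equation}\label{eq:count2}
\SN^{-1}n(t/\La,\BG)\to V+\CV_+(t),\qquad t>0 .
\end{equation}

\textit{Step 4: conclusion.} To prove \eqref{eq:main} it suffices to consider sequences $k=k_Z$ for which $k/Z$ has a limit $s\in(0,1)\cup(1,\infty]$. If $s<1$, then \eqref{eq:count1} gives $Z^{4/3}(1-\lambda_k)\to\SM_-^{-1}(s)$. If $1<s<\infty$, then \eqref{eq:count2} in regime (I) gives $Z^{4/3}\lambda_k\to\SM_+^{-1}(s)$. If $s=\infty$, use regime (II) with $P=(k/Z)^{1/3}$, so that $\SN=k$. Then \eqref{eq:count2} gives $\La\lambda_k\to\alpha^{8/3}$, that is,
\[
Z^{4/3}\lambda_k\sim(\alpha Z/k)^{8/3}.
\]
By \eqref{eq:alpha} the right-hand side is asymptotic to $\Theta(k/Z)$. Theorem \ref{thm:compl}, and with it Theorem \ref{thm:main}, is proved. \qed

\end{document}
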